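# The universal Turán exponent for two-dimensional complexes is 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed 2-dimensional complex $X$, we prove that an $n$-vertex 3-uniform hypergraph containing no homeomorphic copy of $X$ has $O\big(n^{5/2}\sqrt{\log n/\log\log n}\big)$ edges. The best previous bound was $O(n^{8/3})$, due to Sankar. The exponent $5/2$ is optimal and is the one conjectured by Keevash, Long, Narayanan and Scott. We also show that $n^{5/2+\varepsilon}$ edges force a copy of bounded size. The proof reduces the problem to finding quadrangulations in graphs with $Cn^{3/2}$ edges.

## 1. Introduction

We regard a 3-uniform hypergraph (a *3-graph*) as a 2-dimensional simplicial complex. For a 3-graph $X$, let $\mathrm{ex}_{\hom}(n,X)$ be the maximum number of edges in an $n$-vertex 3-graph with no subgraph homeomorphic to $X$. Mader [7] showed that the analogous function for graphs is always $O(n)$. Linial asked for a two-dimensional version of this theorem (see [4]). The basic question is to determine the *universal exponent*: the infimum of those $\alpha$ such that $\mathrm{ex}_{\hom}(n,X)=O_X(n^\alpha)$ for every $X$.

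### Previous results

- Brown, Erdős and Sós [2] proved that $\mathrm{ex}_{\hom}(n,S^2)=\Theta(n^{5/2})$. Hence the universal exponent is at least $5/2$.
- The same order of magnitude was obtained for all closed orientable surfaces by Kupavskii, Polyanskii, Tomon and Zakharov [6], and for the non-orientable ones by Sankar [8].
- For arbitrary $X$, Keevash, Long, Narayanan and Scott [4] proved the bound $O(n^{14/5})$ and conjectured $O(n^{5/2})$. The corresponding statement for random 3-graphs is a theorem of Gundert and Wagner [3].
- The best previous bound for arbitrary $X$ was $O(n^{8/3})$, due to Sankar [9].

### New results

**Theorem 1.** For every 3-graph $X$,
$$\mathrm{ex}_{\hom}(n,X)=O_X\!\left(n^{5/2}\sqrt{\frac{\log n}{\log\log n}}\right).$$
In particular, the universal exponent is exactly $5/2$.

This settles the exponent. It falls short of the literal $O(n^{5/2})$ bound conjectured in [4] by the displayed logarithmic factor, which we do not remove.

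Let $\Delta_t$ be the complete 3-graph on $[t]$, viewed as a complex. A *subdivision* of $\Delta_t$ is a cell decomposition of this space in which every simplex of $\Delta_t$ is a union of cells. A simplicial subdivision of $\Delta_t$ contains a homeomorphic copy of every 3-graph on at most $t$ vertices, so it suffices to treat $\Delta_t$.

Our second result is a two-dimensional analogue of the Kostochka–Pyber theorem [5] on small topological cliques.

**Theorem 2.** Let $t\ge3$ and $\varepsilon>0$, and let $n$ be sufficiently large. Every $n$-vertex 3-graph with at least $n^{5/2+\varepsilon}$ edges contains a simplicial subdivision of $\Delta_t$ with at most $84t^3\lceil1/\varepsilon\rceil^2$ vertices.

The exponent is again optimal. As observed in [4], even a sphere of bounded size requires an exponent strictly greater than $5/2$.

Both theorems follow from one explicit statement.

**Theorem 3.** Let $t\ge3$ and $k,h\ge1$ be integers. Every $n$-vertex 3-graph with at least
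$$2000\,t^{9/2}\,n^{5/2}\,\big(kn^{1/h}+n^{1/k}\big)^{1/2}$$
edges contains a simplicial subdivision of $\Delta_t$ with at most $84t^3kh$ vertices.

For Theorem 1, take $h=\lceil\log n\rceil$ and $k=\lceil2\log n/\log\log n\rceil$, with natural logarithms. Then $n^{1/h}\le3$ and $n^{1/k}\le\sqrt{\log n}$. For Theorem 2, take $k=h=\lceil1/\varepsilon\rceil$.

### Method and credit

The strategy resembles Shapira and Tyomkyn's approach to the Brown–Erdős–Sós problem [10]. They count pairs of triples to turn a 3-graph problem into a problem about graphs with order $n^{3/2}$ edges. In the graph they seek *some* 2-degenerate subgraph with $s$ vertices and $2s-O(1)$ edges, instead of a prescribed one. They then unpack that subgraph in the 3-graph.

We work with a different auxiliary graph: a vertex link in which some two-edge paths are marked as unusable. Inside it we build a quadrangulation of $\Delta_t$ from 2-degenerate strips with $s$ vertices and $2s-5$ edges, where $s$ is not prescribed. The arguments of [4, 9] embed one fixed quadrangulation, which requires common neighbours of triples. The flexible strips avoid that requirement. The graph statement needed in [10] is a conjecture, whereas the one needed here is proved in Section 3.

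Filling a 4-cycle by a double pyramid over a path, and separating the fillings by a random colouring, are ideas from [6, 8, 9]. Lemma 5 refines Sankar's lemma on admissible two-edge paths [9], and uses her breadth-first-search and sampling ideas. To control path lengths, we add ball growing in the style of Awerbuch and Peleg [1]. The main new step is to apply this lemma on two levels: to common links in the 3-graph, and to graphs of three-edge paths inside a single link.

Throughout, $N(x)$ is the neighbourhood of $x$ and $d(x)=|N(x)|$. For a vertex or set $S$, we write $N[S]$ for the closed neighbourhood.

## 2. Linking the neighbours of a vertex

We show that, with few exceptions in total, the neighbours of a vertex are robustly connected to each other by short paths.

**Lemma 4.** Let $\Gamma$ be a graph on $\nu$ vertices and let $k\ge1$ be an integer. There are sets $C(x)\subseteq N(x)$ with $\sum_x|C(x)|\le\nu^{1+1/k}$ such that, for every $x$, any two vertices of $N(x)\setminus C(x)$ are at distance at most $4k+2$ in $\Gamma-x$.

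*Proof.* We process the vertices in rounds. Neighbourhoods are always taken in the whole graph $\Gamma$.

Let $R\neq\emptyset$ be the set of unprocessed vertices. Choose $c\in R$ and define
$$S_0=\{c\},\qquad S_{i+1}=\{x\in R: N[x]\cap N[S_i]\ne\emptyset\}.$$
There is an $i\in\{0,\dots,k-1\}$ with $|N[S_{i+1}]|\le\nu^{1/k}|N[S_i]|$, since otherwise $|N[S_k]|>\nu$. In this round we process $S_{i+1}$, and we call $N[S_i]$ the *kernel* of the round. The closed neighbourhood of every vertex left unprocessed misses this kernel. Hence the kernels of different rounds are disjoint.

Take a breadth-first-search tree, rooted at $c$, of the component of $\Gamma$ containing $c$. For $x\in S_{i+1}$, let $C(x)$ be the set of children of $x$. These sets are disjoint subsets of $N[S_{i+1}]$, so their total size is at most $\nu^{1/k}$ times the size of the kernel. Summing over the rounds gives the required bound.

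Now let $x\in S_{i+1}$ and $y\in N(x)\setminus C(x)$. The depths of $x$ and $y$ differ by at most one and $x$ is not the parent of $y$. So the tree path from $y$ to $c$ avoids $x$. Its length is at most $2(i+1)+1\le2k+1$. Joining two such paths proves the lemma. ∎

Call two distinct nonadjacent vertices $y,y'$ of a graph $J$ **$(q,\ell)$-linked** if the following holds. When $U\subseteq V(J)$ contains each vertex independently with probability $1/q$, then with probability at least $1/2$ there is a $y$–$y'$ path of length at most $\ell$ whose internal vertices all lie in $U$.

Such a path uses a neighbour of $y$ in $U$. Therefore
$$\text{each vertex of a $(q,\ell)$-linked pair has degree at least } q/2. \tag{1}$$

**Lemma 5.** Let $J$ be a bipartite graph on $\nu$ vertices and let $q,k\ge1$ be integers. There are sets $N^*(x)\subseteq N(x)$ with
$$\sum_x|N(x)\setminus N^*(x)|\le12q\,\nu^{1+1/k}$$
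such that, for every $x$, any two distinct vertices of $N^*(x)$ are $(q,12k)$-linked.

*Proof.* Call an ordered edge $(x,y)$ of a graph $\Gamma$ *sound* if strictly more than half of the vertices of $N_\Gamma(x)\setminus\{y\}$ are within distance $4k+2$ of $y$ in $\Gamma-x$.

Apply Lemma 4 to $\Gamma$. If $d_\Gamma(x)\ge2|C(x)|+2$, then $(x,y)$ is sound for every neighbour $y\notin C(x)$. So in all cases at most $2|C(x)|+1$ unsound edges start at $x$. Thus every graph $\Gamma$ has at most $3|V(\Gamma)|^{1+1/k}$ unsound ordered edges.

Let $U$ be the random set in the definition of linkedness. For an ordered edge $(x,y)$ of $J$, let $\pi(x,y)$ be the probability that $(x,y)$ is unsound in $J[U\cup\{x,y\}]$. This event is independent of whether $x$ and $y$ belong to $U$. Taking the expected number of unsound edges of $J[U]$ gives
$$q^{-2}\sum_{(x,y)}\pi(x,y)\le3\nu^{1/k}\,\mathbb E|U|=3\nu^{1+1/k}/q.$$
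Put $N^*(x)=\{y\in N(x):\pi(x,y)\le1/4\}$. The required bound on the sum follows.

Let $y,y'\in N^*(x)$ be distinct. They are nonadjacent because $J$ is bipartite. With probability at least $1/2$, the edge $(x,y)$ is sound in $J[U\cup\{x,y\}]$ and $(x,y')$ is sound in $J[U\cup\{x,y'\}]$. Suppose this happens, and put $W=N(x)\cap U$.

More than half of $W$ is within distance $4k+2$ of $y$ in $J[U\cup\{y\}]$, where we count $y$ itself if $y\in W$. The same holds for $y'$. Some vertex of $W$ is therefore close to both. Hence $J[U\cup\{y,y'\}]$ contains a $y$–$y'$ path of length at most $8k+4\le12k$. ∎

**Lemma 6.** Let $J_1,\dots,J_s$ be graphs whose vertex sets lie in a common set $V$, and let $F\subseteq V$. Suppose that $y_i,y_i'$ are $(q,\ell)$-linked in $J_i$ for each $i$, where $q\ge5(s+|F|)$ is an integer. Then there are $y_i$–$y_i'$ paths in $J_i$, of length at most $\ell$, whose interiors are pairwise disjoint and avoid $F$.

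*Proof.* Colour $V$ independently and uniformly with $q$ colours, with colour classes $U_1,\dots,U_q$. Fix $i$. Call a colour $c$ *available for $i$* if $U_c$ contains the interior of a suitable path in $J_i$, and denote this event by $B_c$. Then $\mathbb P(B_c)\ge1/2$.

Let $c'\neq c$. Given $U_c$, the set $U_{c'}$ is a $1/(q-1)$-random subset of $V\setminus U_c$. So $\mathbb P(B_{c'}\mid U_c)$ is a decreasing function of $U_c$, while $B_c$ is an increasing event in $U_c$. Harris's inequality gives $\mathbb P(B_c\cap B_{c'})\le\mathbb P(B_c)\mathbb P(B_{c'})$.

The number of available colours thus has mean at least $q/2$ and variance at most $q/4$. By Chebyshev's inequality, it is less than $q/4$ with probability at most $4/q$. Since $4s/q<1$, there is a colouring in which every $i$ has at least $q/4\ge s+|F|$ available colours. Greedily assign distinct available colours to $1,\dots,s$, avoiding the colours that appear on $F$. ∎

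## 3. The graph problem

A **cherry** is an unoriented path with two edges. A **quadrangulation of $\Delta_t$ in a graph $L$** is a subdivision of $\Delta_t$ whose 1-skeleton is a subgraph of $L$ and in which every closed 2-cell is a disc bounded by a 4-cycle.

Suppose each cherry of $L$ is declared *good* or *bad*. A quadrangulation is **good** if the boundary of every 2-cell is the union of two good cherries with the same endpoints.

**Proposition 7.** Let $t\ge3$ and $k\ge1$ be integers, and put $A=400t^6$. Let $L$ be a bipartite graph with at most $n$ vertices, $e$ edges and $\beta$ bad cherries. If
$$e^2\ge A\big(n\beta+n^{3+1/k}\big),$$
then $L$ contains a good quadrangulation of $\Delta_t$ with at most $7t^3k$ vertices and at most $7t^3k$ two-dimensional cells.

*Proof.* Put
$$D=\frac{e}{2n},\qquad q=10t^3,\qquad \tau=\binom t3\le\frac{t^3}6.$$
We have
$$D^2\ge An^{1+1/k}/4\qquad\text{and}\qquad D\ge A/4, \tag{2}$$
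where the second inequality follows from the first and $D\le n$.

Repeatedly delete vertices of degree less than $D$. This leaves a graph $L'$ with $e'\ge e/2$ edges and minimum degree at least $D$. From now on, $N(\cdot)$ and $d(\cdot)$ refer to $L'$.

**Step 1: graphs of three-edge paths.** For each ordered pair $(u,v)$ of vertices in opposite classes of $L'$, define a bipartite graph $I_{uv}$ with parts $N(u)$ and $N(v)$. Join $x\in N(u)$ to $y\in N(v)$ if $uxyv$ is a path in $L'$ and both cherries $uxy$ and $xyv$ are good.

Apply Lemma 5 to $I_{uv}$ with parameters $q,k$, and call the resulting sets $N^*_{uv}(\cdot)$. A walk $uxyv$ in $L'$ is **useful** if $y\in N^*_{uv}(x)$. In particular, a useful walk is a path.

Choose a random walk $uxyv$ as follows. Take a uniformly random ordered edge $(x,y)$ of $L'$, and then choose $u\in N(x)$ and $v\in N(y)$ uniformly and independently. The walk can fail to be useful in three ways.

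1. It is not a path, so $u=y$ or $v=x$. This has probability at most $2/D\le8/A$.
2. It contains a bad cherry. A given cherry occurs in a given one of the two positions with probability at most $1/(e'D)\le4n/e^2$. So this has probability at most $8n\beta/e^2\le8/A$.
3. The pair $xy$ is an edge of $I_{uv}$, but $y\notin N^*_{uv}(x)$. By Lemma 5, the number of such walks is at most
$$\sum_{(u,v)}12q\,n^{1/k}\big(d(u)+d(v)\big)\le48q\,e'n^{1+1/k}.$$
Each has probability at most $1/(2e'D^2)$. By (2), their total probability is at most $96q/A$.

Altogether, the walk fails to be useful with probability at most $(16+96q)/A\le961t^3/A$.

**Step 2: a centre for each face.** Choose $x,y,v$ as above. For each $\sigma\in\binom{[t]}3$, independently choose a uniformly random $u_\sigma\in N(x)$. The probability that two of the $u_\sigma$ coincide, or that some walk $u_\sigma xyv$ is not useful, is at most
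$$\frac{\tau^2}{D}+\frac{961t^3\tau}{A}\le\frac{161t^6}{A}<\frac12.$$

We can therefore fix $x$ and distinct vertices $u_\sigma$ with the following property. Let
$$R=\{(y,v): u_\sigma xyv\text{ is useful for every }\sigma\}.$$
If $y$ is uniform in $N(x)$ and $v$ is then uniform in $N(y)$, we have $(y,v)\in R$ with probability at least $1/2$.

Let $Y$ be the set of $y\in N(x)$ for which at least $d(y)/4$ vertices $v$ satisfy $(y,v)\in R$. Writing $\phi=|Y|/d(x)$, we have $\phi+(1-\phi)/4\ge1/2$. Hence $\phi\ge1/3$ and $|Y|\ge D/3$.

**Step 3: the vertices and edges of $\Delta_t$.** This step is a standard codegree count. Call a pair $\{y,y'\}\subseteq Y$ *rich* if at least $t^2$ vertices $v$ satisfy $(y,v),(y',v)\in R$, and *poor* otherwise. We claim that $Y$ contains $t$ vertices all of whose pairs are rich.

Suppose not. Let $Y_v=\{y\in Y:(y,v)\in R\}$ and $M=\sum_v|Y_v|$. By (2) we have $D^2\ge100t^6n$, so
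$$M\ge|Y|D/4\ge D^2/12\ge2tn.$$
By Turán's theorem, $Y_v$ contains at least $|Y_v|^2/(2t)-|Y_v|/2$ poor pairs. Summing over $v$ and using Cauchy–Schwarz, we count at least
$$\frac{M^2}{2tn}-\frac M2\ \ge\ \frac{M^2}{4tn}\ \ge\ \frac{|Y|^2D^2}{64tn}\ >\ t^2\binom{|Y|}2$$
poor pairs with multiplicity. But each poor pair is counted fewer than $t^2$ times. This contradiction proves the claim.

Let $y_1,\dots,y_t$ be given by the claim. Greedily choose distinct vertices $v_{ij}=v_{ji}$, one for each pair $\{i,j\}\subseteq[t]$, such that $(y_i,v_{ij}),(y_j,v_{ij})\in R$.

All the vertices $u_\sigma,y_i,v_{ij}$ are distinct, since useful walks are paths. Moreover, $y_i,y_j\in N^*_{u_\sigma v_{ij}}(x)$ for every $\sigma$. Thus
$$y_i\text{ and }y_j\text{ are $(q,12k)$-linked in }I_{u_\sigma v_{ij}}. \tag{3}$$

**Step 4: cutting the faces into hexagons.** Let $i\in\sigma$ and pick any $j\in\sigma\setminus\{i\}$. By (1) and (3), the vertex $y_i$ has at least $q/2=5t^3$ neighbours $a$ in $I_{u_\sigma v_{ij}}$. For each of them, $u_\sigma a y_i$ is a good cherry.

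We may therefore greedily choose distinct new vertices $a_{\sigma,i}$, for all $\sigma$ and $i\in\sigma$, such that every $u_\sigma a_{\sigma,i}y_i$ is a good cherry. There is enough room, because the set $F$ of all the vertices $y_i,v_{ij},u_\sigma,a_{\sigma,i}$ has size
$$|F|=t+\binom t2+4\tau\le t^3.$$

In $\Delta_t$, place $y_i$ at vertex $i$, place $v_{ij}$ at the midpoint of edge $ij$, and place $u_\sigma$ at the centre of face $\sigma$. Place $a_{\sigma,i}$ at the midpoint of the segment from $u_\sigma$ to $y_i$. These segments divide $\Delta_t$ into $3\tau$ discs, bounded by the hexagons
$$u_\sigma\,a_{\sigma,i}\,y_i\,v_{ij}\,y_j\,a_{\sigma,j}\qquad(\{i,j\}\subset\sigma).$$
Each of these hexagons is a cycle in $L'$.

**Step 5: filling the hexagons with strips.** We have $q\ge5(3\tau+|F|)$. By (3) and Lemma 6, we can choose for each hexagon a $y_i$–$y_j$ path of length at most $12k$ in $I_{u_\sigma v_{ij}}$, so that the interiors of these paths are pairwise disjoint and avoid $F$.

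Consider one hexagon. Write $u=u_\sigma$ and $v=v_{ij}$, and write its path as
$$y_i=p_0,\ x_1,\ p_1,\ \dots,\ x_r,\ p_r=y_j,\qquad 1\le r\le6k.$$
Put $x_0=a_{\sigma,i}$ and $x_{r+1}=a_{\sigma,j}$. In $L'$, every $x_l$ is adjacent to $u$ and every $p_l$ is adjacent to $v$.

Draw the path $x_0p_0x_1\cdots p_rx_{r+1}$ horizontally, with $u$ above it and $v$ below it, and draw these edges. This is a quadrangulated disc bounded by our hexagon. Its cells are
$$u\,x_l\,p_l\,x_{l+1}\quad(0\le l\le r)\qquad\text{and}\qquad v\,p_{l-1}\,x_l\,p_l\quad(1\le l\le r).$$
A cell of the first kind is bounded by the cherries $ux_lp_l$ and $ux_{l+1}p_l$. A cell of the second kind is bounded by the cherries $x_lp_{l-1}v$ and $x_lp_lv$. All of these are good, by the definition of $I_{uv}$ and the choice of $x_0$ and $x_{r+1}$.

Every interior edge of this disc has an interior vertex as an endpoint. Hence different discs share only vertices and edges of their boundary hexagons, and together they form a good quadrangulation of $\Delta_t$. It has at most $t^3+3\tau\cdot12k\le7t^3k$ vertices and at most $3\tau(12k+1)\le7t^3k$ two-dimensional cells. ∎

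When no cherry is bad, we obtain a statement about graphs with no logarithmic loss.

**Corollary 8.** For $t\ge3$, every $n$-vertex graph with at least $60t^3n^{3/2}$ edges contains a quadrangulation of $\Delta_t$.

*Proof.* Pass to a bipartite subgraph with at least half the edges. Apply Proposition 7 with $\beta=0$ and $k=\lceil\log_2n\rceil$. ∎

For fixed $t$ this is tight up to the constant, since there are $C_4$-free graphs with $\Omega(n^{3/2})$ edges.

## 4. Proof of Theorem 3

Put $\Phi=kn^{1/h}+n^{1/k}$, and suppose the given 3-graph has $m\ge2000t^{9/2}n^{5/2}\Phi^{1/2}$ edges. A random partition of the vertices gives a tripartite subgraph $H$, with parts $V_1,V_2,V_3$, that has at least $2m/9$ edges.

**The auxiliary graph.** For $b\in V_3$, let $L_b$ be the bipartite graph between $V_1$ and $V_2$ whose edges are the pairs $xy$ with $bxy\in E(H)$. Let $e_b$ be its number of edges.

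For each unordered pair $\{u,y\}$ contained in $V_1$ or in $V_2$, define a bipartite graph $J_{uy}$ between the other two parts by
$$bx\in E(J_{uy})\iff ubx,\ ybx\in E(H).$$
Thus, for $b\in V_3$, the path $uxy$ is a cherry of $L_b$ exactly when $x$ is a neighbour of $b$ in $J_{uy}$.

Put $q'=70t^3k$. Apply Lemma 5 to each $J_{uy}$ with parameters $q',h$, and call the resulting sets $N^*_{uy}(\cdot)$. Declare the cherry $uxy$ of $L_b$ good if $x\in N^*_{uy}(b)$, and bad otherwise. If $\beta_b$ is the number of bad cherries in $L_b$, then
$$\sum_b\beta_b\le\binom n2\cdot12q'n^{1+1/h}\le420\,t^3k\,n^{3+1/h}.$$
With $A=400t^6$, it follows that
$$\sum_bA\big(n\beta_b+n^{3+1/k}\big)\le168000\,t^9n^4\Phi.$$
On the other hand, Cauchy–Schwarz gives
$$\sum_be_b^2\ge\frac{(2m/9)^2}{n}\ge197000\,t^9n^4\Phi.$$
So some $L_b$ satisfies the hypothesis of Proposition 7. Fix this $b$. Let $Q$ be a good quadrangulation of $\Delta_t$ in $L_b$, with at most $7t^3k$ vertices and with $s\le7t^3k$ two-dimensional cells.

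**Unpacking.** The boundary of each 2-cell of $Q$ consists of two good cherries $uxy$ and $ux'y$. Then $x,x'\in N^*_{uy}(b)$, so $x$ and $x'$ are $(q',12h)$-linked in $J_{uy}$.

Since $q'\ge5(s+|V(Q)|)$, Lemma 6 gives for each 2-cell a path
$$x=z_0,\ z_1,\ \dots,\ z_r=x',\qquad2\le r\le12h,$$
in the corresponding graph $J_{uy}$. The interiors of these paths are pairwise disjoint and avoid $V(Q)$.

By the definition of $J_{uy}$, the triples
$$uz_{l-1}z_l\quad\text{and}\quad yz_{l-1}z_l\qquad(1\le l\le r)$$
are edges of $H$. They form a triangulated disc with boundary cycle $uxyx'$.

Because $r\ge2$, every simplex of this disc that is not on its boundary contains one of $z_1,\dots,z_{r-1}$. Such a simplex belongs to no other disc and is not in the 1-skeleton of $Q$. Replacing every 2-cell of $Q$ by its triangulated disc therefore gives a simplicial subdivision of $\Delta_t$ contained in $H$. Its number of vertices is at most
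$$7t^3k+7t^3k(12h-1)=84t^3kh.\qquad\blacksquare$$

## 5. The remaining factor

By Corollary 8, the graph problem itself costs no logarithm. The loss in Theorem 1 arises in unpacking. The quadrangulation may have order $k$ cells, and making their fillings disjoint costs a factor $\sqrt k$ in the number of edges. Keeping the strips this short costs a factor $n^{1/(2k)}$. Balancing the two gives $\sqrt{\log n/\log\log n}$. Whether this factor can be replaced by a constant, as conjectured in [4], remains open.
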